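\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Complexity of homeomorphism between plane continua]{The complexity of the homeomorphism relation between plane continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homeomorphism of one-dimensional, locally connected continua in the plane is Borel bi-reducible with the complete orbit equivalence relation of Polish group actions. The same follows for compact metric spaces of any given positive dimension, for compact subsets of $[0,1]^n$, $n\geq 2$, up to abstract or ambient homeomorphism, and for absolute retracts in $\R^3$. The method also shows that every Polish group is a quotient of a closed subgroup of the unitary group.
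\end{abstract}
\maketitle

\section*{Introduction}
This note concerns the problem of classifying compact metric spaces of bounded dimension up to homeomorphism. We prove that it is already as hard for locally connected curves in the plane as it is for arbitrary compact metric spaces.

Classification problems are compared as follows. For equivalence relations $\mathsf{E}$ and $\mathsf{F}$ on standard Borel spaces $X$ and $Y$, one says that $\mathsf{E}$ is \textit{Borel reducible} to $\mathsf{F}$ if some Borel map $f:X\to Y$ satisfies $x\,\mathsf{E}\,x'\iff f(x)\,\mathsf{F}\,f(x')$. Among the orbit equivalence relations of Borel actions of Polish groups there is one to which all others reduce \cite{BK}, and we call a relation \textit{complete} if it is Borel bi-reducible with that one. A strictly lower level is that of the relations \textit{classifiable by countable structures}, which are those reducible to isomorphism of countable graphs. For the general theory, see \cite{Gao} and \cite{Hjorth}.

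Building on work of M. Sabok \cite{Sabok}, J. Zielinski \cite{Z} proved that homeomorphism of compact metric spaces is complete. This was strengthened to continua by C. Chang and S. Gao \cite{CG1}, to locally connected continua by T. Cie\'sla \cite{Ciesla}, and to absolute retracts by P. Krupski and B. Vejnar \cite{KV}. None of these reductions bounds the dimension of the spaces it produces.

In finite dimensions much less has been known. Following \cite{CG2}, let $\mathsf{H}_n$ and $\mathsf{C}_n$ denote homeomorphism of compact subsets and of subcontinua of $[0,1]^n$, and let $\mathsf{R}_n$ relate two compact subsets when a homeomorphism of $[0,1]^n$ takes one to the other. For $n\geq2$ these relations are not classifiable by countable structures \cite{Hjorth,CG2}. J. Dud\'ak and Vejnar \cite{DV} obtained the same conclusion for one-dimensional, locally connected plane continua and for absolute retracts in $\R^3$. They noted that completeness of $\mathsf{H}_n$ was unknown, and asked for the exact complexity of homeomorphism of $n$-dimensional compacta, $n\geq1$. Our main result settles these problems.

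\begin{thm}\label{main}
For every Borel action of a Polish group on a standard Borel space $Y$, there is a Borel map $y\mapsto\Phi(y)$ from $Y$ to the one-dimensional, locally connected subcontinua of $[0,1]^2$ such that the following are equivalent:
\begin{enumerate}
\item $y$ and $y'$ lie in the same orbit;
\item some homeomorphism of $[0,1]^2$ takes $\Phi(y)$ onto $\Phi(y')$;
\item $\Phi(y)$ and $\Phi(y')$ are homeomorphic.
\end{enumerate}
\end{thm}

\begin{cor}\label{all}
For every $n\geq2$, the relations $\mathsf{C}_n$, $\mathsf{H}_n$ and $\mathsf{R}_n$ are complete. So is homeomorphism of $n$-dimensional compacta, or of $n$-dimensional locally connected continua, for every $n\geq1$, and so is homeomorphism of absolute retracts in $\R^3$.
\end{cor}

None of these dimensions can be lowered, since zero-dimensional compacta \cite{CaG}, compact subsets of the line \cite{CG2} and absolute retracts in the plane \cite{DV} are all classifiable by countable structures.

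The proof does not use the completeness results above. Given a Polish group $G$, we first construct a $G_\delta$ subset $E$ of the square and a continuous map $E\to G$ along which every left translation of $G$ lifts to a homeomorphism of the square. This is the main new step. The set $E$ consists of tips of hairs in a set resembling the Lelek fan \cite{Lelek} and the hairy arcs of J. Aarts and L. Oversteegen \cite{AO}. Next, a point of a $G$-space is coded by a sequence of open subsets of $G$, in the manner of H. Becker and A. S. Kechris \cite{BK}, and these are pulled back to $E$. Finally, we mark the resulting sets by small stars placed in the holes of a Sierpi\'nski carpet. Marking sets by small objects that accumulate on them is the device of \cite{Z}, where stars of different valence are also suggested.

A zero-dimensional version of the first step answers a question of Kechris. The abelian case is due to Gao and V. Pestov \cite{GP}.

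\begin{thm}\label{unitary}
Every Polish group is a topological quotient of a closed subgroup of the unitary group $U(\ell^2)$, with the strong operator topology. Consequently, some action of $U(\ell^2)$ has a complete orbit equivalence relation.
\end{thm}

\subsection*{Preliminaries}
Let $I=[0,1]$ and $\N=\{1,2,\dots\}$. Intervals are nondegenerate, and for a closed interval $P$ we write $\lambda_P$ for the increasing affine bijection $I\to P$. Norms of functions are supremum norms. Spaces of compact sets carry the Vietoris topology. By an observation of Kechris and S. Solecki (see \cite{Z}), homeomorphism of compact metric spaces is Borel reducible to an orbit equivalence relation, so only lower bounds need proof.

A family of sets is \textit{null} if for each $\varepsilon>0$ only finitely many members have diameter above $\varepsilon$. Homeomorphisms of $I^2$ that are the identity outside the respective members of a pairwise disjoint null family combine to a single homeomorphism. A \textit{carpet} in a closed topological disc $D$ is what remains of $D$ after removing the interiors of a null sequence of pairwise disjoint closed discs that lie in the interior of $D$ and have dense union. We will need three classical facts.
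\begin{enumerate}
\item[(P1)] If $W\subseteq\R^2$ is open and connected and $j,j':I^2\to W$ are orientation-preserving embeddings, then $\theta\circ j=j'$ for some homeomorphism $\theta$ of $\R^2$ that is the identity outside $W$. This is the disc theorem, a standard consequence of the Schoenflies theorem.
\item[(P2)] If $g:U\to U'$ is a homeomorphism between open subsets of $\R^2$ and $\varepsilon:U\to(0,\infty)$ is continuous, there is a piecewise linear homeomorphism $g':U\to U'$ with $|g'(x)-g(x)|<\varepsilon(x)$ for all $x$ (\cite{Moise}, Ch.\ 6).
\item[(P3)] Carpets are locally connected continua. Any carpet in $D$ is taken to any other by a homeomorphism of $D$ that fixes $\partial D$ pointwise (\cite{Whyburn}, extended over the holes by the Schoenflies theorem).
\end{enumerate}

\section*{Homeomorphism of plane continua}
Let $c:I\to I$ be the Cantor function, let $(a_n)$ enumerate the dyadic rationals in $(0,1)$, and let $J_n=c^{-1}(a_n)$. For finite sequences $t\in\N^{<\N}$, define closed intervals by $J_\emptyset=I$ and $J_{tn}=\lambda_{J_t}[J_n]$, and put $c_t=c\circ\lambda_{J_t}^{-1}:J_t\to I$. The $J_{tn}$ are pairwise disjoint, lie in the interior of $J_t$, and are the nondegenerate fibres of $c_t$. Every subinterval of $I$ contains some $J_t$.

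Let $X$ be a nonzero separable real Banach space, and let $\mathcal{L}$ be the separable Banach space of \textit{loops}, that is, of continuous maps $I\to X$ vanishing at $0$ and $1$. Fix loops $\omega_n$ such that the pairs $(a_n,\omega_n)$ are dense in $I\times\mathcal{L}$. For a sequence $t$ with last entry $n$, write $\omega_t=\omega_n$, and let $u_t:I\to X$ be the continuous function equal to $\omega_t\circ c_t$ on $J_t$ and to $0$ elsewhere. Set $u_\emptyset=0$, and define
\[
\varphi(z)=\sum_t\|u_t(z)\|\in[0,\infty],\qquad \pi(z)=\sum_t u_t(z)\quad\text{if }\varphi(z)<\infty .
\]
Then $\varphi$ is lower semicontinuous. It is finite at the endpoints of each $J_t$. On the other hand, if $n$ is chosen with $\|\omega_n(a_n)\|>1$, then $\varphi$ is infinite at the common point of $J_{tn},J_{tnn},J_{tnnn},\dots$. So \textit{$\varphi$ takes both finite and infinite values on every interval}.

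\begin{prop}\label{lift}
For every surjective linear isometry $f$ of $X$ there are an increasing homeomorphism $h$ of $I$ and a continuous $s:I\to\R$ such that $\varphi(h(z))=\varphi(z)+s(z)$ for all $z$, and $\pi(h(z))=f(\pi(z))$ whenever $\varphi(z)<\infty$.
\end{prop}

\begin{proof}
The loops $\omega_n'=f^{-1}\circ\omega_n$ satisfy the same density condition as the $\omega_n$. We use primes for the objects built from them, so that $\varphi'=\varphi$ and $\pi'=f^{-1}\circ\pi$. We will match the two systems by a back-and-forth in which their roles are symmetric.

A \textit{tree} is a finite nonempty set $S\subseteq\N^{<\N}$ closed under initial segments. Let $\partial S=\{tn\mid t\in S,\ tn\notin S\}$ and $\pi_S=\sum_{t\in S}u_t$. The intervals $J_t$, $t\in\partial S$, are pairwise disjoint, and $\pi_S$ is constant on each. A \textit{chart} for $S$ is a continuous nondecreasing surjection $q:I\to I$ such that
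\begin{itemize}
\item the nondegenerate fibres of $q$ are exactly the $J_t$, $t\in\partial S$;
\item writing $q(J_t)$ for the value of $q$ on $J_t$, the pairs $(q(J_t),\omega_t)$, $t\in\partial S$, are dense in $I\times\mathcal{L}$.
\end{itemize}
For example, $c$ is a chart for $\{\emptyset\}$. If $q$ is a chart for $S$, then $\pi_S=\alpha\circ q$ for some loop $\alpha$. Call a finite family of pairwise disjoint closed subintervals of $(0,1)$, each of length less than $\eta$, an \textit{$\eta$-family}. A function \textit{lives on} such a family if it vanishes outside the interiors of its members.

\begin{claim}\label{insert}
Let $q$ be a chart for $S$, and let $v:I\to X$ be a continuous function living on an $\eta$-family $\mathcal{P}$. For each $P\in\mathcal{P}$ choose, as we may, $t_P\in\partial S$ with $q(J_{t_P})$ in the interior of $P$ and $\|\omega_{t_P}-v\circ\lambda_P\|<\delta$. Then $T=S\cup\{t_P\mid P\in\mathcal{P}\}$ has a chart $r$ with
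\[
\|r-q\|<\eta\quad\text{and}\quad\|\pi_T-\pi_S-v\circ r\|<\delta .
\]
\end{claim}

On $J_{t_P}$ let $r=\lambda_P\circ c_{t_P}$. On the closure of each component of $I\setminus\bigcup_PJ_{t_P}$, let $r$ be $q$ followed by the increasing affine map that makes its range the closure of the corresponding component of $I\setminus\bigcup\mathcal{P}$. Then $r$ is a chart for $T$, the density condition being inherited from $q$ and $c$. Each of these affine maps moves the endpoints of its domain by less than $\eta$, and on $J_{t_P}$ both $q$ and $r$ take values in $P$. So $\|r-q\|<\eta$. Finally, $\pi_T-\pi_S-v\circ r$ equals $(\omega_{t_P}-v\circ\lambda_P)\circ c_{t_P}$ on $J_{t_P}$ and vanishes off these intervals. This proves the claim.

\begin{claim}\label{step}
Let $q,q'$ be charts for $S,S'$ in the unprimed and primed systems respectively, let $t_0\in\partial S$, and let $\varepsilon,\eta>0$. There are trees $T,T'$ with
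\[
S\cup\{t_0\}\subseteq T\subseteq S\cup\partial S,\qquad S'\subseteq T'\subseteq S'\cup\partial S',
\]
and charts $r,r'$ for them, within $\eta$ of $q,q'$ respectively, such that $\|\pi_T(z)-\pi'_{T'}(z')\|<\varepsilon$ whenever $r(z)=r'(z')$.
\end{claim}

Write $\pi_S=\alpha\circ q$ and $\pi'_{S'}=\beta\circ q'$, and put $\delta=\varepsilon/6$ and $\xi=q(J_{t_0})\in(0,1)$. Decrease $\eta$ so that $\eta<\xi<1-\eta$, and so that $\alpha$ and $\beta$ vary by less than $\delta$ on intervals of length at most $\eta$. Cover $[\eta,1-\eta]$ by the interiors of a chain of short overlapping intervals, with $\xi$ in just one of them, and assign these alternately to two families. This gives $\eta$-families $\mathcal{P}$ and $\mathcal{P}'$, with $\xi\notin\bigcup\mathcal{P}$, and continuous functions $\chi,\chi'\geq0$ living on $\mathcal{P},\mathcal{P}'$ respectively, such that $\chi+\chi'\leq1$ with equality on $[\eta,1-\eta]$.

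Take a closed interval $P_0\subseteq(\eta,1-\eta)$ of length less than $\eta$, disjoint from $\bigcup\mathcal{P}$, with $\xi$ in its interior. Let $w$ equal $\omega_{t_0}\circ\lambda_{P_0}^{-1}$ on $P_0$ and $0$ elsewhere, and put
\[
\Delta=\beta-\alpha-w,\qquad v=w+\chi\Delta,\qquad v'=-\chi'\Delta .
\]
Then $(\beta+v')-(\alpha+v)=(1-\chi-\chi')\Delta$. This vanishes on $[\eta,1-\eta]$. Elsewhere its norm is less than $2\delta$, since there $w=0$ and $\alpha,\beta$ have norm less than $\delta$.

Apply Claim \ref{insert} to $v$ and $\mathcal{P}\cup\{P_0\}$. Since $v=w$ on $P_0$, we may take $t_{P_0}=t_0$. The resulting $T$ and $r$ satisfy
\[
\|\pi_T-(\alpha+v)\circ r\|\leq\|\pi_T-\pi_S-v\circ r\|+\|\alpha\circ q-\alpha\circ r\|<2\delta .
\]
In the same way $v'$ and $\mathcal{P}'$ give $T'$ and $r'$ with $\|\pi'_{T'}-(\beta+v')\circ r'\|<2\delta$. Adding the three estimates proves the claim.

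\medskip
We now construct trees $S_k,S_k'$ with charts $q_k,q_k'$, starting from $S_0=S_0'=\{\emptyset\}$ and $q_0=q_0'=c$. Writing $\pi_k=\pi_{S_k}$ and $\pi'_k=\pi'_{S_k'}$, we require that
\begin{equation}\label{close}
\|\pi_k(z)-\pi_k'(z')\|<2^{-k}
\end{equation}
whenever $q_k(z)=q_k'(z')$. Given stage $k$, compactness provides $\eta_k>0$ such that \eqref{close} holds whenever $|q_k(z)-q_k'(z')|\leq4\eta_k$, and we take $\eta_k\leq\eta_{k-1}/2$ if $k>0$. Stage $k+1$ comes from Claim \ref{step} with $\varepsilon=2^{-k-1}$ and $\eta=\eta_k$. At even stages we let $t_0$ be the first sequence outside $S_k$, in a fixed enumeration of $\N^{<\N}$ in which each sequence follows its proper initial segments. At odd stages we exchange the two systems. Thus $\bigcup_kS_k=\bigcup_kS_k'=\N^{<\N}$.

The charts converge uniformly to continuous nondecreasing surjections $q$ and $q'$, which are within $2\eta_k$ of $q_k$ and $q_k'$. Hence \eqref{close} holds for all $k$ on
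\[
R=\{(z,z')\in I^2\mid q(z)=q'(z')\}.
\]
As $S_{k+1}\setminus S_k\subseteq\partial S_k$, the functions $u_t$ added at any one stage have disjoint supports. Therefore
\[
\varphi(z)=\sum_k\|\pi_{k+1}(z)-\pi_k(z)\|,\qquad \varphi'(z')=\sum_k\|\pi'_{k+1}(z')-\pi'_k(z')\| .
\]
By \eqref{close}, on $R$ the $k$th terms of these series differ by less than $2^{-k}+2^{-k-1}$. Summing the differences gives a continuous $\widetilde{s}:R\to\R$ with $\varphi'(z')=\varphi(z)+\widetilde{s}(z,z')$ on $R$.

If $q$ were constant on an interval $J$, then $J\times\{z'\}\subseteq R$ for some $z'$, and $\varphi$ would be either finite throughout $J$ or infinite throughout $J$. We have seen that this is impossible. So $q$ is a homeomorphism, and likewise so is $q'$. Put $h=(q')^{-1}\circ q$ and $s(z)=\widetilde{s}(z,h(z))$. Then $\varphi\circ h=\varphi+s$. If $\varphi(z)<\infty$, letting $k\to\infty$ in \eqref{close} gives $\pi'(h(z))=\pi(z)$, that is, $\pi(h(z))=f(\pi(z))$.
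\end{proof}

The function $\pi$ is not continuous in $z$, but it is continuous on the graph
\[
\Gamma=\{(z,\varphi(z))\mid\varphi(z)<\infty\}.
\]
Indeed, for a tree $S$, we have $\|\pi(z)-\pi_S(z)\|\leq\varphi(z)-\sum_{t\in S}\|u_t(z)\|$. The right side is continuous on $\Gamma$, and at any given point it is small for large $S$. Also, $\Gamma$ is a $G_\delta$ set, being the difference of the closed set $\{(z,\tau)\mid\tau\geq\varphi(z)\}$ and the union over $n$ of the closed sets $\{(z,\tau)\mid\tau\geq\varphi(z)+\frac1n\}$.

\begin{prop}\label{cover}
Let $G$ be an uncountable Polish group. There are a dense open set $\Omega\subseteq(0,1)^2$, a nonempty $G_\delta$ set $E\subseteq(0,1)^2\setminus\Omega$ without isolated points, and a continuous map $p:E\to G$ with the following properties.
\begin{enumerate}
\item[(a)] For every $\gamma\in G$ there is an orientation-preserving homeomorphism $g$ of $I^2$, fixing the corners, with $g[\Omega]=\Omega$, $g[E]=E$, and $p(g(e))=\gamma\,p(e)$ for $e\in E$.
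\item[(b)] Each $e\in E$ is the upper end of a vertical segment that otherwise lies in $\Omega$, and has arbitrarily small open neighborhoods $V$ with $V\cap\Omega$ connected.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d\leq1$ be a compatible left-invariant metric on $G$, and let $X$ be the closed linear span of the functions $d(\gamma,\cdot)$ in $\ell^\infty(G)$. The map $\gamma\mapsto d(\gamma,\cdot)$ is isometric, and we use it to identify $G$ with a subset of $X\setminus\{0\}$. This subset is $G_\delta$ because $G$ is Polish. Left translation by $\gamma$ induces a surjective linear isometry $f_\gamma$ of $X$, with $f_\gamma(\gamma')=\gamma\gamma'$ for $\gamma'\in G$. Carry out the construction above with this $X$, choosing $\omega_1$ to pass through $1_G$.

Identify $I^2$ with $I\times[-\infty,\infty]$ by an increasing homeomorphism in the second coordinate, and set
\begin{align*}
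\Omega&=\{(z,\tau)\mid0<z<1,\ -\infty<\tau<\varphi(z)\},\\
E&=\{(z,\varphi(z))\in\Gamma\mid\pi(z)\in G\},\qquad p(z,\varphi(z))=\pi(z).
\end{align*}
Then $\Omega$ is open by lower semicontinuity, and dense because $\varphi$ is infinite on a dense set. By the preceding remarks $p$ is continuous and $E$ is $G_\delta$. Since $\pi(0)=\pi(1)=0$, the set $E$ lies in the open square. It is nonempty, since on the middle-thirds Cantor set of $J_1$ the function $\varphi$ is finite and $\pi=u_1$ takes every value of $\omega_1$.

For (a), apply Proposition \ref{lift} to $f_\gamma$ and let $g(z,\tau)=(h(z),\tau+s(z))$. It follows that $p$ maps the countable set of isolated points of $E$ to a left-invariant subset of $G$. As $G$ is uncountable, there are no isolated points.

The first part of (b) is clear. For the second, given $e=(z,\varphi(z))$ and $\varepsilon>0$, take a short open interval $J\subseteq(0,1)$ about $z$ on which $\varphi>\varphi(z)-\varepsilon/2$. Let $V=J\times(\varphi(z)-\varepsilon,\varphi(z)+\varepsilon)$. Then $V\cap\Omega$ is the union of a horizontal strip and of vertical intervals meeting that strip, so it is connected.
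\end{proof}

Local connectedness will be obtained by filling open sets with carpets. The \textit{Whitney squares} of an open set $U\subseteq(0,1)^2$ are the maximal closed dyadic squares $Q$ with $\diam Q\leq\dist(Q,\R^2\setminus U)$. They cover $U$, have disjoint interiors, and form a null family that is locally finite in $U$. Let $\Sigma(U)$ be the union of the standard Sierpi\'nski carpets in these squares.

\begin{prop}\label{carpets}
Let $U,U'\subseteq(0,1)^2$ be open, and let $g$ be a homeomorphism of $I^2$ with $g[U]=U'$. Then some homeomorphism of $I^2$ agrees with $g$ outside $U$ and takes $\Sigma(U)$ onto $\Sigma(U')$.
\end{prop}

\begin{proof}
Apply (P2) with $\varepsilon(x)=\dist(g(x),\R^2\setminus U')$. This function tends to $0$ at $\partial U$, so we may assume that $g$ is piecewise linear on $U$. Then $U$ has a locally finite triangulation in which every Whitney square $Q$ of $U$, and the preimage $g^{-1}[Q']$ of every Whitney square $Q'$ of $U'$, is a finite subcomplex. Choose a carpet in each triangle, and let $C$ be their union. Then $C\cap Q$ is a carpet in $Q$, and $g[C]\cap Q'$ is a carpet in $Q'$. Applying (P3) in each square, we get homeomorphisms $\theta$ and $\theta'$ of $I^2$, equal to the identity outside $U$ and $U'$ respectively, with $\theta[\Sigma(U)]=C$ and $\theta'[g[C]]=\Sigma(U')$. The map $\theta'\circ g\circ\theta$ is as required.
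\end{proof}

Now fix a Borel action of a Polish group $G$ on $Y$. By \cite{BK}, Theorem 5.2.1, we may assume that $Y$ is Polish and the action is continuous. Replacing $G$ by $G\times\R$, with $\R$ acting trivially, we may assume that $G$ is uncountable. Let $\Omega$, $E$ and $p$ be as in Proposition \ref{cover}, and let $(U_i)_{i\in\N}$ be a basis for $Y$.

Choose distinct points $e_k\in E$ and labels $i(k)\in\N$ so that $\{e_k\mid i(k)=i\}$ is dense in $E$ for every $i$. Next choose pairwise disjoint connected open sets $W_k\subseteq\Omega$ with
\[
\diam W_k<2^{-k},\qquad e_k\in\overline{W_k}\subseteq\Omega\cup\{e_k\}.
\]
This can be done inductively, since $e_k$ is not in the closure of any earlier set: take a short vertical segment below $e_k$, and replace each of its points $x\neq e_k$ by the open disc about $x$ of radius $\frac12\dist(x,\R^2\setminus\Omega)$. Let $B_k\subseteq W_k$ be a closed square with center $b_k$, and let $j_k:I^2\to B_k$ be an orientation-preserving similarity onto it. Finally, let $A_i\subseteq I^2$ be a star made of $i+2$ segments issuing from the center of $I^2$ and meeting $\partial I^2$ in a single point, its \textit{foot}.

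For $y\in Y$, define
\begin{align*}
E_i^y&=\{e\in E\mid p(e)^{-1}\cdot y\in U_i\}, & N_y&=\{k\mid e_k\in E^y_{i(k)}\},\\
D_i^y&=\{b_k\mid k\in N_y,\ i(k)=i\}, & \Omega_y&=\Omega\setminus\textstyle\bigcup_{k\in N_y}B_k .
\end{align*}
The sets $E_i^y$ are open in $E$ and cover $E$. The squares $B_k$ accumulate only on $\overline{E}$, which misses $\Omega$, so $\Omega_y$ is open. Put
\[
\Phi(y)=(I^2\setminus\Omega)\ \cup\ \Sigma(\Omega_y)\ \cup\bigcup_{k\in N_y}j_k[\partial I^2\cup A_{i(k)}].
\]

\begin{prop}\label{forward}
Suppose $y$ and $y'$ lie in the same orbit. Then there are a label-preserving bijection $\sigma:N_y\to N_{y'}$ and a homeomorphism $\widehat{g}$ of $I^2$, fixing the corners, such that $\widehat{g}\circ j_k=j_{\sigma(k)}$ for all $k\in N_y$, and $\widehat{g}[\Phi(y)]=\Phi(y')$.
\end{prop}

\begin{proof}
Let $y'=\gamma\cdot y$, and take $g$ from Proposition \ref{cover}(a). Then $p(g(e))^{-1}\cdot y'=p(e)^{-1}\cdot y$, so $g[E_i^y]=E_i^{y'}$ for all $i$.

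The sets $N_y$ and $N_{y'}$ are infinite, and we construct $\sigma$ by a back-and-forth. Along with the $n$th pair $k\mapsto m$, we choose a connected open set $O_k$ of diameter less than $2^{-n}$ that meets both $g[W_k]$ and $W_m$, is disjoint from the sets chosen earlier, and has $\overline{O_k}\subseteq\Omega$.

For odd $n$, let $k$ be the least unmatched element of $N_y$, and let $i=i(k)$. The point $g(e_k)\in E_i^{y'}$ lies outside $\Omega$. So by Proposition \ref{cover}(b) it has an open neighborhood $V$ of diameter less than $2^{-n}$, missing the earlier sets, with $V\cap\Omega$ connected. The nonempty relatively open set $V\cap E_i^{y'}$ contains $e_m$ for infinitely many $m$ with label $i$. Choose an unmatched one, and note that $m\in N_{y'}$. Both $g[W_k]$ and $W_m$ meet $V\cap\Omega$, since $V$ contains $g(e_k)$ and $e_m$. Join them by a path in $V\cap\Omega$, and let $O_k$ be a small connected open neighborhood of this path. For even $n$, start with the least unmatched $m\in N_{y'}$, take $V$ about $e_m$, and find an unmatched $k$ with label $i=i(m)$ and $e_k\in g^{-1}[V]\cap E_i^y$. Then choose $O_k$ as before.

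For $k\in N_y$, take orientation-preserving embeddings
\[
j_k':I^2\to g[W_k]\cap O_k,\qquad j_k'':I^2\to O_k\cap W_{\sigma(k)} .
\]
Each of $(g[W_k])$, $(O_k)$ and $(W_{\sigma(k)})$ is a null family of pairwise disjoint connected open subsets of $\Omega$. So by (P1) there are homeomorphisms $\theta_1,\theta_2,\theta_3$ of $I^2$, equal to the identity outside $\Omega$, such that for all $k\in N_y$,
\[
\theta_1\circ g\circ j_k=j_k',\qquad\theta_2\circ j_k'=j_k'',\qquad\theta_3\circ j_k''=j_{\sigma(k)} .
\]
Then $g_1=\theta_3\circ\theta_2\circ\theta_1\circ g$ preserves $\Omega$ and satisfies $g_1\circ j_k=j_{\sigma(k)}$, so $g_1[\Omega_y]=\Omega_{y'}$. By Proposition \ref{carpets} we may alter $g_1$ on $\Omega_y$ so that it takes $\Sigma(\Omega_y)$ onto $\Sigma(\Omega_{y'})$. The result is $\widehat{g}$.
\end{proof}

\begin{prop}\label{backward}
Suppose $F$ is a homeomorphism between two closed subsets of $I^2$, whose domain contains every $D_i^y$, and $F[D_i^y]=D_i^{y'}$ for all $i$. Then $y$ and $y'$ lie in the same orbit.
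\end{prop}

\begin{proof}
The points $e_k$ with $k\in N_y$ and $i(k)=i$ are dense in $E_i^y$, which has no isolated points, and $|b_k-e_k|<2^{-k}$. So the set of accumulation points of $D_i^y$ is $\overline{E_i^y}$. Hence $F$ takes $\overline{E_i^y}$ onto $\overline{E_i^{y'}}$ for each $i$. Taking closures of unions, it takes $\overline{E}$ onto itself. Since $E$ is a dense $G_\delta$ in $\overline{E}$, the Baire category theorem gives $e\in E$ with $F(e)\in E$. Put
\[
x=p(e)^{-1}\cdot y,\qquad x'=p(F(e))^{-1}\cdot y' .
\]
If $x\in U_i$, then $e\in E_i^y$, so $F(e)\in\overline{E_i^{y'}}$, and by continuity $x'\in\overline{U_i}$. As this holds for every basic neighborhood of $x$, we have $x=x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The squares $B_k$, $k\in N_y$, together with the closed holes of the carpets making up $\Sigma(\Omega_y)$, form a null family of pairwise disjoint squares in $(0,1)^2$. Their union is dense because $\Omega$ is dense. Removing their interiors from $I^2$ leaves a carpet, and $\Phi(y)$ is this carpet with a null sequence of stars attached at their feet. So $\Phi(y)$ is a locally connected continuum. It has empty interior in the plane, so it is one-dimensional.

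The condition $k\in N_y$ is open in $y$. For a dyadic square $Q$, the number $\dist(Q,\R^2\setminus\Omega_y)$ is the infimum of $\dist(Q,\R^2\setminus\Omega)$ and the numbers $\dist(Q,B_k)$, $k\in N_y$. So it is a Borel condition on $y$ that $Q$ be a Whitney square of $\Omega_y$. Thus $\Phi(y)$ is the union of those members of a fixed countable family of sets that meet certain Borel conditions. It follows that $\{y\mid\Phi(y)\cap V\neq\emptyset\}$ is Borel for every open $V$, so $\Phi$ is Borel.

By Proposition \ref{forward}, (1) implies (2), and (2) clearly implies (3). For the remaining implication, note that every neighborhood of a point of the carpet contains a simple closed curve. Hence $D_i^y$ consists of exactly those points of $\Phi(y)$ that are the center of a neighborhood homeomorphic to a star with $i+2$ arms. So a homeomorphism $\Phi(y)\to\Phi(y')$ takes $D_i^y$ onto $D_i^{y'}$ for all $i$, and Proposition \ref{backward} gives (1).
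\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
For $\mathsf{C}_n$, $\mathsf{H}_n$ and $\mathsf{R}_n$, use $\Phi(y)\times\{0\}^{n-2}$. For spaces of dimension exactly $n\geq2$, attach an $n$-cell to $\Phi(y)$ at a corner of $I^2$. The map $\widehat{g}$ fixes that corner, and the description of $D_i^y$ in the last proof remains valid.

For absolute retracts, let $L_y\subseteq\R^3$ be the square $I^2\times\{0\}$ together with, for each $k\in N_y$, a copy of $A_{i(k)}$ of diameter less than $2^{-k}$ standing above $B_k$ and meeting the square only at its foot, which we place at $b_k$. The copies are fixed independently of $y$, so $y\mapsto L_y$ is Borel. Contracting all but finitely many stars deformation retracts $L_y$ onto a contractible polyhedron, by a homotopy with arbitrarily small tracks. A compactum dominated in this way by polyhedra is an absolute neighborhood retract \cite{Hanner}. Being contractible, $L_y$ is an absolute retract.

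If $y$ and $y'$ lie in the same orbit, then $\widehat{g}$ extends over the stars to a homeomorphism $L_y\to L_{y'}$. Conversely, any homeomorphism $L_y\to L_{y'}$ preserves the square, which is the set of points with no one-dimensional neighborhood. So it takes stars to stars and $D_i^y$ onto $D_i^{y'}$, and Proposition \ref{backward} applies.
\end{proof}

\section*{The unitary group}
Let $G$ be a Polish group, which we may again assume to be uncountable, and let $X$ and $f_\gamma$ be as in the proof of Proposition \ref{cover}. We now replace $I$ by the Cantor space $Z=2^{\N}$, where there is no order to preserve. Fix a dense sequence $(x_n)$ in $X$. For $z\in Z$, and also for finite partial functions $z$ from $\N$ to $\{0,1\}$, redefine
\[
\varphi(z)=\sum_{z(n)=1}\|x_n\|,\qquad\pi(z)=\sum_{z(n)=1}x_n\quad\text{if }\varphi(z)<\infty .
\]
As before, $\varphi$ is lower semicontinuous on $Z$, and $\pi$ is continuous on the graph $\Gamma\subseteq Z\times\R$ of the finite part of $\varphi$. The range of $\pi$ is dense in $X$.

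\begin{prop}\label{cantor}
For every surjective linear isometry $f$ of $X$ there are $h\in\Homeo(Z)$ and $s\in C(Z,\R)$ such that $\varphi\circ h=\varphi+s$, and $\pi\circ h=f\circ\pi$ wherever $\varphi$ is finite.
\end{prop}

\begin{proof}
We define finite partial functions $w_t,w_t'$ for $t\in2^{<\N}$, starting with empty functions. Put $\Delta_t=\pi(w_t')-f(\pi(w_t))$. At each $t$ we pick $n$ outside the domain of $w_t$ and $m$ outside the domain of $w_t'$, and for $i=0,1$ we let $w_{ti}$ extend $w_t$ by $n\mapsto i$. As the length of $t$ grows, we cycle through the following steps.
\begin{enumerate}
\item[(i)] Take $f(x_n)$ close to $\Delta_t$ and $x_m$ close to $-\Delta_t$, and let $w'_{ti}$ extend $w_t'$ by $m\mapsto1-i$. Then $\Delta_{t0}=\Delta_t+x_m$ and $\Delta_{t1}=\Delta_t-f(x_n)$ are as small as we like.
\item[(ii)] Take $n$ least possible and $x_m$ close to $f(x_n)$, and let $w'_{ti}$ extend $w_t'$ by $m\mapsto i$. Then $\Delta_{t0}$ and $\Delta_{t1}$ are as close to $\Delta_t$ as we like.
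\item[(iii)] Proceed as in (ii), but take $m$ least possible and then choose $n$.
\end{enumerate}
We can thus ensure that $\|\Delta_t\|<2^{-|t|}$ for all $t$. By (ii) and (iii), each $b\in2^{\N}$ determines total functions $z=\bigcup_kw_{b|k}$ and $z'=\bigcup_kw'_{b|k}$. The maps $b\mapsto z$ and $b\mapsto z'$ are continuous bijections onto $Z$, so $h(z)=z'$ defines a homeomorphism. We have
\[
\varphi(z)=\sum_k\|f(\pi(w_{b|k+1}))-f(\pi(w_{b|k}))\|,\qquad\varphi(z')=\sum_k\|\pi(w'_{b|k+1})-\pi(w'_{b|k})\| .
\]
The $k$th terms are continuous in $b$ and differ by less than $2^{-k}+2^{-k-1}$, and summing the differences gives $s$. Since $\Delta_{b|k}\to0$, also $\pi(z')=f(\pi(z))$ when $\varphi(z)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
The Polish group $M=C(Z,\R)\rtimes\Homeo(Z)$ acts continuously on $Z\times\R$ by $(s,h)\cdot(z,\tau)=(h(z),\tau+s(h(z)))$. Let $H$ be the subgroup of those $g\in M$ that preserve $\Gamma$ and satisfy $\pi\circ g=f_\gamma\circ\pi$ on $\Gamma$ for some $\gamma\in G$. This $\gamma$ is unique, as $\pi$ has dense range, and we denote it by $\rho(g)$. By Proposition \ref{cantor}, the homomorphism $\rho:H\to G$ is onto.

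Suppose $g_k\in H$ converge to $g\in M$, and let $\gamma_k=\rho(g_k)$. The closed set $\{(z,\tau)\mid\tau\geq\varphi(z)\}$ is preserved by each $g_k$, and so by $g$. Hence $g$ preserves $\Gamma$. For $e\in\Gamma$ we then have $f_{\gamma_k}(\pi(e))=\pi(g_ke)\to\pi(ge)$. So the isometries $f_{\gamma_k}$ converge pointwise on $X$, and in particular $\gamma_k=f_{\gamma_k}(1_G)$ is $d$-Cauchy. The same applies to $\gamma_k^{-1}$. Polish groups are complete in their two-sided uniformity, so $\gamma_k$ converges to some $\gamma\in G$. Then $f_{\gamma_k}\to f_\gamma$ pointwise, whence $g\in H$ and $\rho(g)=\gamma$. Thus $H$ is closed and $\rho$ is continuous.

Let $\mathcal{B}$ be the countable set of clopen subsets of $Z$. The bounded linear map $\ell^1(\mathcal{B})\to C(Z,\R)$ given by $a\mapsto\sum_Ba_B1_B$ is $\Homeo(Z)$-equivariant. It is onto, because every continuous function is an absolutely convergent series of locally constant ones, and a locally constant $s$ is the image of some $a$ with $\|a\|_1\leq2\|s\|$. So the Polish group $\widetilde{M}=\ell^1(\mathcal{B})\rtimes\Homeo(Z)$ maps continuously onto $M$. The preimage $\widetilde{H}$ of $H$ is closed and maps continuously onto $G$. By the open mapping theorem for Polish groups, $G$ is a topological quotient of $\widetilde{H}$.

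It remains to embed $\widetilde{M}$ in $U(\ell^2)$. Let $\psi(a,h)=\exp(-\|a\|_1)$. Then
\[
\psi\big((a,h)^{-1}(a',h')\big)=\prod_{B\in\mathcal{B}}\exp(-|a_B-a'_B|),
\]
and $e^{-|t|}$ is positive definite on $\R$. So $\psi$ is a continuous positive definite function on $\widetilde{M}$, and is therefore a diagonal matrix coefficient of a continuous unitary representation on a separable Hilbert space. Add to this representation the permutation representation on $\ell^2(\mathcal{B})$. If the images of $(a_k,h_k)$ converge strongly to the identity, then $\|a_k\|_1\to0$, and each clopen set is eventually fixed by $h_k$, so $h_k\to\mathrm{id}$. The sum is thus a topological embedding, and its image is closed because $\widetilde{M}$ is Polish.

Finally, a continuous action of $G$ gives an action of $\widetilde{H}$ with the same orbits. By the Mackey--Hjorth theorem (\cite{Gao}, Theorem 3.5.2), the orbit equivalence relation of an action of a closed subgroup is Borel reducible to that of an action of the whole group. Starting from a complete action proves the last assertion.
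\end{proof}

\end{document}
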